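\documentclass[leqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}[Thm]{Question}

\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{D}}
\def\FF{\mathcal{F}}
\def\NN{\mathcal{N}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ram}{Ram}

\begin{document}

\title{The uniruled moduli spaces of special cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hassett's divisor $\CC_d$ is uniruled if and only if $d\leq 84$ or $d=92,96,108$, and that it has nonnegative Kodaira dimension otherwise. This settles the twenty discriminants left open by the work of Nuer, Lai, and Tanimoto and V\'arilly-Alvarado. The main tool is a lower bound for the weights of modular forms, obtained from pencils of K3 surfaces on Fano threefolds of genus 12.
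\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we decide, for every $d$, whether the moduli space $\CC_d$ of special cubic fourfolds of discriminant $d$ is uniruled. A smooth complex cubic fourfold $X$ belongs to $\CC_d$ if the algebraic part of $H^4(X,\Z)$ has a saturated rank two sublattice of discriminant $d$ containing the square of the hyperplane class. By Hassett's work \cite{Has00}, $\CC_d$ is irreducible of dimension 19 when $d>6$ and $d\equiv 0,2\pmod 6$, and is empty otherwise. We only consider these values of $d$.

Extending the classical cases $d=8,12,14,20$, Nuer \cite{Nue17} proved that $\CC_d$ is unirational for $d\leq 38$ and $d=44$. Lai \cite{Lai17} showed that $\CC_{42}$ is uniruled, and Farkas and Verra \cite{FV21} showed that it is unirational. In the other direction, Tanimoto and V\'arilly-Alvarado \cite[Theorem 1.1]{TVA} proved that $\CC_d$ has nonnegative Kodaira dimension for every $d>44$ outside the list
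\[
48,50,54,56,60,62,66,68,72,74,78,80,84,90,92,96,108,120,132,180.
\]
We show that sixteen of these twenty spaces are uniruled and that the other four are not. Together with the results just quoted, this gives:

\begin{Thm}\label{main}
The moduli space $\CC_d$ is uniruled if and only if $d\leq 84$ or $d\in\{92,96,108\}$. For all other $d$ its Kodaira dimension is nonnegative.
\end{Thm}

In particular, the smallest discriminant with nonnegative Kodaira dimension, which was bounded from below in \cite{Nue17}, is 86. We stress that in the new cases we prove uniruledness, and not unirationality.

Nuer parametrizes $\CC_d$ by finding a surface on its generic member. We argue instead on the period domain, where we must exclude modular forms whose weight is small compared with their order of vanishing along the $(-2)$-hyperplanes. Modular forms were used to prove uniruledness by Gritsenko and Hulek \cite{GH14}. The idea of bounding the weight by degrees of Heegner divisors is due to Peterson \cite{Pet15} and was developed in \cite{BBFW,Bar25}. That bound alone is too weak for $d\geq 48$, so we show that a form of small weight has to vanish on further Heegner divisors. This is in the spirit of the result of Farkas and Popa \cite{FP05} that divisors of small slope on the moduli space of curves contain the K3 locus.

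The extra vanishing comes from pencils of hyperplane sections of Fano threefolds of genus 12 whose base curve has three components. These pencils sweep out only a locus of codimension two in $\CC_d$. However, they meet the self-intersections of the Heegner divisors containing them, and this compensates for the negative normal bundle. All of the calculations can be checked by hand.

The same argument applies to the moduli space $\NN_d$ of polarized K3 surfaces of degree $d$ whenever the two period domains agree:

\begin{Thm}\label{K3}
The moduli space $\NN_d$ is uniruled for $d=62,74,78$.
\end{Thm}

\section{Review: The divisors $\CC_d$ and modular forms}

All lattices are even, $U$ is the hyperbolic plane, and a \emph{root} is a vector of square $-2$. For a lattice $L$ of signature $(2,n)$ we write $D(L)=L^\vee/L$ for its discriminant group, $\DD_L$ for its period domain, $\Gamma_L\subset O^+(L)$ for the subgroup acting trivially on $D(L)$, and $\FF_L=\Gamma_L\backslash\DD_L$. For $\xi\in L^\vee$ of negative square, $\xi^\perp$ denotes both a sublattice of $L$ and a hyperplane in $\DD_L$. If $\xi$ is primitive in $L^\vee$, then $|D(\xi^\perp)|=|\xi^2|\,|D(L)|$.

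In this section $17\leq n\leq 19$ and $D(L)$ has at most three generators. Then $L$ contains $U^{\oplus2}$ and is determined by $n$ and its discriminant form \cite{Nik79}. Moreover, \emph{Eichler's criterion} holds: two primitive vectors of $L^\vee$ with the same square and the same class in $D(L)$ are $\Gamma_L$-equivalent \cite{GHS13}.

\begin{Prop}[{\cite{Has00}, \cite[Sections 2 and 3]{TVA}}]\label{periods}
Write $d=6\nu+2\epsilon$ with $\epsilon\in\{0,1\}$, and set
\[
L_d=B_d\oplus U\oplus E_8(-1)^{\oplus2},\qquad
B_d=\begin{pmatrix}-2&1&0\\1&-2&\epsilon\\0&\epsilon&2\nu\end{pmatrix}.
\]
Then $\CC_d$ is birational to $\Gamma_d\backslash\DD_{L_d}$. Here $\Gamma_d=\Gamma_{L_d}$ if $\epsilon=1$. If $\epsilon=0$, then $\Gamma_d$ contains $\Gamma_{L_d}$ with index two and acts on $D(L_d)=\Z/2\nu\oplus\Z/3$ through $(\pm1,1)$.
\end{Prop}

From the matrix $B_d$ we read off the discriminant form:
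\begin{equation}\label{disc}
q(j)=\frac{3j^2}{d}\ \text{ on }\Z/d\ \ (\epsilon=1),\qquad
q(j,i)=\frac{3j^2}{d}-\frac{2i^2}{3}\ \text{ on }\Z/2\nu\oplus\Z/3\ \ (\epsilon=0).
\end{equation}

For $\Gamma_L\subset\Gamma\subset O^+(L)$, the ramification divisor $\Ram$ of $\DD_L\to\Gamma\backslash\DD_L$ is the union of the hyperplanes $\rho^\perp$ whose reflection $s_\rho$ lies in $\pm\Gamma$ \cite{GHS07}. Take such a $\rho$ primitive in $L$, with $\rho^2=-2m$. Then $\eta=\rho/m$ lies in $L^\vee$ and $s_\rho(x)=x+(x.\rho)\eta$. Hence
\begin{equation}\label{refl}
(s_\rho-1)D(L)\text{ is cyclic of order $m$, generated by $\eta$, and }\eta^2=-2/m.
\end{equation}

Let $F\neq0$ be a modular form of weight $w$ for $\Gamma_L$. At each zero-dimensional cusp, $\DD_L$ is a tube domain over a cone and $F$ has a Fourier expansion $\sum a(\ell)e^{2\pi i\,\ell.z}$. We say that $F$ has \emph{type} $(w,k)$, where $k>0$, if
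\begin{itemize}
\item[(i)] $F$ vanishes to order at least $k$ along $\delta^\perp$ for every root $\delta\in L$, and
\item[(ii)] at each such cusp, $\ell.v\geq k$ whenever $a(\ell)\neq0$ and $v\neq0$ is a vector in the closed cone such that translation by $v$ belongs to $\Gamma_L$.
\end{itemize}
The \emph{slope} $s(L)$ is the infimum of $w/k$ over all such forms. Let $\lambda$ be the $\Q$-line bundle of modular forms of weight one. It is ample on the Baily--Borel compactification, and we use the same letter for its pullbacks. We need the usual dictionary between modular and pluricanonical forms in both directions.

\begin{Prop}\label{dictionary}
\textup{(a)} If $s(L)>n$, then $\FF_L$ is uniruled.

\textup{(b)} Suppose that every unipotent element of $\pm\Gamma$ lies in $\Gamma_L$. Then $\Gamma\backslash\DD_L$ has a projective toroidal compactification $\overline\FF$ with canonical singularities. Every $\Gamma$-invariant form $F$ of type $(w,k)$ with $\dv F\geq k\Ram$ defines an effective $\Q$-divisor
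\[
E\sim_\Q kK_{\overline\FF}+(w-nk)\lambda
\]
whose pullback to $\DD_L$ is $\dv F-k\Ram$.
\end{Prop}

\begin{proof}
Let $dz$ be the translation invariant volume form of a tube domain, which has weight $-n$. A primitive $v$ as in (ii) defines a toroidal boundary divisor. Along it $dz$ has a simple pole and $F$ has order $\min\{\ell.v: a(\ell)\neq0\}$.

If $\FF_L$ is not uniruled, the canonical class $K$ of a resolution of its Baily--Borel compactification is pseudoeffective \cite{BDPP}. So for rational $t>0$ some multiple $k(K+t\lambda)$ has a nonzero section. Its pullback $F\,dz^{\otimes k}$ descends to the quotient by each root reflection and is regular along each boundary divisor. Thus $F$ has type $((n+t)k,k)$, which proves (a).

For (b), the compactification exists by \cite[Theorem 2.1]{GHS07} and \cite[Appendix]{Ma18}. The hypothesis excludes irregular cusps, so there is no ramification along the boundary \cite{Ma21}. Hence a power of $F\,dz^{\otimes k}$ descends to a section which is regular in codimension one on $\overline\FF$.
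\end{proof}

Forms can be restricted to hyperplanes by the quasi-pullback construction (see \cite[Section 8]{GHS13}).

\begin{Lem}\label{restrict}
Let $F$ have type $(w,k)$ and order exactly $a$ along $\xi^\perp$. Then the restriction of $F(z)/(z.\xi)^a$ is a form of type $(w+a,k)$ for the lattice $\xi^\perp$. In particular, $a\geq s(\xi^\perp)k-w$.
\end{Lem}

\begin{proof}
Elements of $\Gamma_{\xi^\perp}$ extend to elements of $\Gamma_L$ fixing $\xi$, which gives modularity. Condition (i) is clear. In a tube domain the restriction is a constant multiple of the $a$-th normal derivative of $F$. Its Fourier exponents are therefore restrictions of those of $F$, which gives (ii).
\end{proof}

Finally, let $\gamma\in D(L)$ and $m>0$ satisfy $q(\gamma)\equiv-2m\pmod2$. The Heegner divisor $H(\gamma,m)$ is the sum of the $\xi^\perp$ over all $\xi\in L^\vee$ of class $\gamma$ and square $-2m$. It is reduced if $2\gamma\neq0$, while $H(0,1)$ contains each root hyperplane twice.

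\begin{Prop}\label{degree}
Let $n=18$ or $19$, and put $c_{18}=263$, $c_{19}=211$. If $F\neq0$ has weight $w$ and $\dv F\geq\sum a_iH(\gamma_i,m_i)$ with $a_i\geq0$, then
\[
w\geq\frac{c_n}{\sqrt{|D(L)|}}\sum a_im_i^{n/2}.
\]
\end{Prop}

\begin{proof}
Measure degrees of divisors against $\lambda^{n-1}$, normalized so that $\dv F$ has degree $w$. By \cite{Kud03,BK03}, the degree of $H(\gamma,m)$ is the negative of the $(\gamma,m)$-th coefficient of the Eisenstein series of weight $\kappa=1+n/2$ attached to $L$, with constant term 1. By \cite{BK01}, this degree equals
\[
\frac{(2\pi)^\kappa m^{n/2}}{\Gamma(\kappa)\sqrt{|D(L)|}}\,\mathfrak S,\qquad
\mathfrak S=\sum_{c\geq1}\frac1{c^{n+2}}\sum_{b\in(\Z/c)^*}\ \sum_{x\in L/cL}e^{2\pi i b((x+\gamma)^2/2+m)/c}.
\]
The radical of $L/cL$ has at most $c^3$ elements, so the inner Gauss sum has absolute value at most $c^{(n+5)/2}$. Therefore $|\mathfrak S-1|\leq\sum_{c\geq2}\varphi(c)c^{-17/2}<0.004$. It remains to note that $(2\pi)^\kappa/\Gamma(\kappa)$ exceeds $264.2$ for $n=18$ and $212$ for $n=19$.
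\end{proof}

\section{Explicit pencils of K3 surfaces of genus 12}\label{pencils}

We consider five pairs of lattices $M\subset M^+$, described in Table \ref{lattices}. The lattice $M$ has a basis $C_1,C_2,C_3$ with $C_2^2=C_3^2=-2$, and the class $h=C_1+C_2+C_3$ has square 22. In cases I--IV we obtain $M^+$ by adjoining one basis vector $R$. In case V we adjoin two basis vectors $R,R'$ with $R.R'=1$. We write $\zeta$ and $\zeta'$ for the components of $R$ and $R'$ orthogonal to $M$.

\begin{table}[ht]
\caption{The lattices $M\subset M^+$. The last row refers to $R'$ and $\zeta'$.}
\label{lattices}
\begin{tabular}{|c||c|c|c||c|c|c|}
\hline
&$C_1^2$&$(C_1.C_2,\,C_1.C_3,\,C_2.C_3)$&$\det M$&$R^2$&$(R.C_i)$&$-\zeta^2\det M$\\\hline
I&$0$&$(5,4,4)$&242&$-2$&$(2,0,0)$&436\\\hline
II&$0$&$(8,2,3)$&232&$-2$&$(0,5,0)$&364\\\hline
III&$0$&$(6,4,3)$&248&$-2$&$(0,4,1)$&396\\\hline
IV&$0$&$(5,4,4)$&242&$-2$&$(0,3,0)$&340\\\hline
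V&$-2$&$(5,5,4)$&324&$0$&$(2,4,1)$&459\\
&&&&$-2$&$(3,0,0)$&540\\\hline
\end{tabular}
\end{table}

\subsection{Short vectors}
On $M^+/\Z h$ consider the form $\langle x,y\rangle=(x.h)(y.h)-22\,x.y$, and put $Q(x)=\langle x,x\rangle$. Table \ref{short} gives generators $v_i$ with sum zero, together with the numbers $p_{ij}=-\langle v_i,v_j\rangle$ for $i<j$, in lexicographic order.

\begin{table}[ht]
\caption{The form $Q$ on $M^+/\Z h$}
\label{short}
\footnotesize
\begin{tabular}{|c||c|c|c|}
\hline
&$v_i$&$p_{ij}$&all $\pm x\neq0$ with $Q(x)\leq69$, and $Q(x)$\\\hline
I&$C_1+R,\,C_2,\,C_3,\,-R$&$33,22,22,46,14,12$&$R$ (48)\\\hline
II&$C_1,\,C_2+R,\,C_3,\,-R$&$36,14,50,24,4,15$&$C_3$ (53); $C_2+R$ (64); $R,\,C_1-R$ (69)\\\hline
III&$C_1,\,C_2+R,\,C_3,\,-R$&$12,38,50,28,16,3$&$C_2+R$ (56); $R,\,C_1-R,\,C_3$ (69)\\\hline
IV&$C_1,\,C_2+R,\,C_3,\,-R$&$20,34,27,28,8,18$&$R$ (53); $C_2+R$ (56)\\\hline
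V&$C_1+R',\,C_2+R,$&$22,33,11,11,12,$&$R$ (49); $R'$ (53); $C_2+R$ (64)\\
&$C_3,\,-R,\,-R'$&$10,20,27,21,1$&\\\hline
\end{tabular}
\end{table}

We have $Q(\sum x_iv_i)=\sum_{i<j}p_{ij}(x_i-x_j)^2$. So $Q$ is positive definite and $M^+$ is hyperbolic. One checks that $Q\geq48$ on the sum of each proper nonempty subset of the $v_i$. If $\max x_i-\min x_i\geq2$, the inequality $(x_i-x_j)^2\geq|x_i-x_j|$ bounds $Q$ below by the sum of two such values, hence by 96. The last column of the table is therefore found by inspecting the subset sums. It shows in particular that
\begin{equation}\label{unique}
\text{$R$ and $R'$ are determined in $M^+$ by their squares and their products with the $C_i$.}
\end{equation}

Embed $M^+$ primitively in the K3 lattice $\Lambda$, and let $T=M^\perp$, of signature $(2,17)$. The vectors $\zeta,\zeta'$ are primitive in $T^\vee=\Lambda/M$. Their squares are different from $-2$ and $-1/2$, so $\zeta^\perp$ and $\zeta'^\perp$ are not root hyperplanes. As $Q$ does not take the value 44, no root of $M^+$ is orthogonal to $h$. Hence there is a marked K3 surface $S_0$ with $\Pic S_0=M^+$ on which $h$ is ample.

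\begin{Lem}\label{irreducible}
Each $C_i$ is the class of a smooth irreducible curve on $S_0$.
\end{Lem}

\begin{proof}
The class $C=C_i$ is primitive, and it is effective by Riemann--Roch. So it suffices to show that no irreducible curve of class $A\neq C$ has $A.C<0$. Such an $A$ is a root, and $A'=C-A$ is effective with $A'^2\geq C^2$. Since $Q\geq48$ on nonzero vectors, a nonzero effective class of nonnegative square has degree at least 7.

If $C^2=0$, then $C.h\leq10$, so $A.h\leq3$. If $C^2=-2$, then $C.h\leq9$. In this case either $A.h\leq4$, or else $A'.h\leq4$, which forces $A'^2=-2$ and $A'.C=-1$. So there is always a root other than $C$, of degree between 1 and 4, which is negative on $C$. This root has $Q\in\{45,48,53,60\}$. By Table \ref{short} it is $R$ (cases I and IV), $C_3$ (case II) or $R'$ (case V). None of these is negative on a class $C_i$ different from itself.
\end{proof}

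\subsection{The pencils}
By a $V_{22}$ we mean a smooth Fano threefold $V\subset\P^{13}$ with $\Pic V=\Z K_V$ and $-K_V^3=22$. It has $b_3(V)=0$. We use the following facts.

\begin{Thm}\label{Fano}
\textup{(a) (Mukai \cite{Muk02}; see \cite[Section 2]{GLT15})} A polarized K3 surface $(S,h)$ of degree 22 with no class $x\in\Pic S$ satisfying $0<(x.h)^2-22x^2\leq37$ is Brill--Noether general, and is a hyperplane section of a $V_{22}$.

\textup{(b) (Beauville \cite{Bea04})} The forgetful map from pairs $(V,S)$, with $S$ a smooth hyperplane section of a $V_{22}$, to polarized K3 surfaces is smooth.

\textup{(c) (Prokhorov \cite{Pro90})} The $V_{22}$ with infinite automorphism group depend on at most one modulus.
\end{Thm}

By (a), $S_0$ lies on such a threefold $V_0$. Represent the $C_i$ by irreducible curves, and let $\ell_0$ be the pencil of hyperplane sections of $V_0$ with base curve $C_1\cup C_2\cup C_3$. Every smooth member contains $M$ in its Picard lattice, and the monodromy fixes $M$ pointwise. Near $S_0$ we therefore have a period map from $\ell_0$ to $\DD_T$.

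\begin{Lem}\label{transverse}
The image of this period map is not contained in $\zeta^\perp$, nor in $\zeta'^\perp$.
\end{Lem}

\begin{proof}
Suppose that it lies in $\zeta^\perp$. The Picard lattice of a very general member $S$ near $S_0$ then contains $R$ and is contained in $M^+$. The monodromy preserves this lattice and fixes the $C_i$, so it fixes $R$ by \eqref{unique}. By the global invariant cycle theorem, $R$ comes from a rational class on a smooth compactification $\widetilde V\to V_0$ of the total space of the smooth members. Now $H^2(\widetilde V,\Q)$ is spanned by $h$ and by exceptional divisors, and the latter meet $S$ only inside the base curve. Thus $R\in M\otimes\Q$, which is false. The same argument applies to $R'$.
\end{proof}

Next we check that Proposition \ref{dictionary}(b) applies to $\Gamma_T$ and to every form of type $(w,k)$. Since $|D(T)|$ has an odd prime factor, a unipotent isometry cannot act on $D(T)$ as $-1$. We claim that no reflection does so either, so that $\Ram$ consists of root hyperplanes. In case V the Gram matrix of $M$ has rank one modulo 3, so $2D(T)$ is not cyclic and \eqref{refl} gives the claim. In the other cases write $\det M=2t$. The dual basis of $M$ shows that $D(T)$ is cyclic, with a generator of square $u/2t$, where $u=25$ for $t=121$ and $u=5$ for $t=116,124$. By \eqref{refl}, a reflection acting as $-1$ would give a solution of $uj^2\equiv-1\pmod t$. There is none, as one sees modulo 11 and modulo 4 respectively.

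Let $G$ be a form of type $(w,k)$ for $T$, vanishing to order $m$ along $\zeta^\perp$ and $m'$ along $\zeta'^\perp$. In cases I--IV we set $m'=0$. Let $E\subset\overline\FF$ be the associated divisor. Deform $S_0$ to a nearby surface $S$ whose period is very general in $\DD_T$. The threefold deforms with it, by Theorem \ref{Fano}(b), and so do the curves $C_i$, because $h^1(S_0,\mathcal O(C_i))=0$. In cases I--IV we take $C_1$ general in its elliptic pencil. We obtain a pencil $\ell$ on a threefold $V\supset S$, with a period map $f\colon\ell\to\overline\FF$ whose image is not contained in $E$. We estimate three intersection numbers.

First,
\begin{equation}\label{Ef}
E.f\geq m+m'.
\end{equation}
Indeed, by Lemma \ref{transverse} the local period map of $\ell_0$ meets $\zeta^\perp$ and $\zeta'^\perp$ at the isolated point $S_0$. By Hurwitz's theorem, the local period map of $\ell$ also meets these hyperplanes. They occur in the pullback of $E$ with multiplicities $m$ and $m'$. Since the period of $S$ does not lie on them, we also see that $f$ is not constant.

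Second,
\begin{equation}\label{lambdaf}
0\leq\lambda.f\leq1.
\end{equation}
To see this, let $\omega_s$ be the residue of $1/s$, for $s$ in the two-dimensional subspace of $H^0(V,-K_V)$ defining $\ell$. If $\phi$ is a modular form of weight $b$ for $\Gamma_T$, then $\phi(\omega_s)$ is homogeneous of degree $b$ in $s$, and holomorphic where the member $s=0$ is smooth. Near a singular member, the Petersson norm $|\phi(\omega_s)|(\omega_s.\overline\omega_s)^{b/2}$ grows at most like a power of a logarithm. On the other hand $\omega_s.\overline\omega_s$ stays away from zero, as one sees by integrating near a smooth point of that member, which is reduced because $\Pic V=\Z K_V$. So $\phi(\omega_s)$ is a polynomial of degree $b$. For suitable $b$ these forms embed the Baily--Borel compactification, and \eqref{lambdaf} follows.

Third,
\begin{equation}\label{Kf}
-K_{\overline\FF}.f\geq3\ \text{ in cases I--IV},\qquad -K_{\overline\FF}.f\geq2\ \text{ in case V}.
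\end{equation}
As $\overline\FF$ has canonical singularities, it is enough to prove this on a resolution. Every rational curve through the very general point $[S]$ is free \cite[II.3.11]{Kol96}. So $-K.f$ is the dimension at $f$ of the space of maps from $\P^1$ sending $0$ to $[S]$. Reparametrizations account for two dimensions. In cases I--IV, varying $C_1$ makes $\ell$ run through the lines through $S$ in a net of hyperplane sections containing $C_2\cup C_3$. By Theorem \ref{Fano}(c), hyperplane sections of the $V_{22}$ with infinite automorphism group have at most $14<17$ moduli, so $H^0(V,T_V)=0$. Also $H^1(V,T_V(-S))=H^1(V,\Omega_V^2)=0$, whence $H^0(S,T_V|_S)=0$. The Kodaira--Spencer map $H^0(S,N_{S/V})\to H^1(S,T_S)$ is therefore injective, and the period map of the net is an immersion at $S$. This supplies the third dimension.

Substituting \eqref{Ef}, \eqref{lambdaf} and \eqref{Kf} into $E.f=k\,K_{\overline\FF}.f+(w-17k)\lambda.f$, we arrive at the following result.

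\begin{Thm}\label{pencil}
Let $G$ be a form of type $(w,k)$ for $T$, vanishing to order $m$ along $\zeta^\perp$ and, in case \textup{V}, to order $m'$ along $\zeta'^\perp$. Then
\[
w\geq20k+m\ \text{ in cases \textup{I--IV}},\qquad w\geq19k+m+m'\ \text{ in case \textup{V}}.
\]
\end{Thm}

\section{Uniruledness of $\CC_d$ for $48\leq d\leq84$ and $d=92,96,108$}

Let $e,f$ now denote the standard basis of $U$. Put $\widetilde\Lambda=\Lambda\oplus U$ and $\widetilde M=M\oplus U$. The orthogonal projection $\pi\colon\widetilde\Lambda\to\widetilde M^\vee$ is surjective with kernel $T$. We enlarge $T$ by taking preimages under $\pi$.

\subsection{Four lattices of signature $(2,18)$}
In cases I--IV define $r\in\widetilde\Lambda$ and an integer $\Delta$ by Table \ref{vectors}.

\begin{table}[ht]
\caption{The vectors $r$}
\label{vectors}
\begin{tabular}{|c||c|c|c|}
\hline
&$r$&$(r.C_i)$&$\Delta$\\\hline
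I&$R+C_3$&$(6,4,-2)$&133\\\hline
II&$R+C_3$&$(2,8,-2)$&141\\\hline
III&$R+C_2+2e-2f$&$(6,2,4)$&149\\\hline
IV&$R+C_1+C_3+2e-2f$&$(4,12,2)$&157\\\hline
\end{tabular}
\end{table}

In each case $r^2=-4$ and $r=\zeta+2\sigma$ with $\sigma\in\widetilde M^\vee$. From Table \ref{lattices} we get $\sigma^2=-\Delta/\det M$. Hence
\[
T_\Delta=\pi^{-1}(\Z\sigma)
\]
has signature $(2,18)$ and $|D(T_\Delta)|=\Delta$. The vector $\xi=\sigma/\sigma^2$ is primitive in $T_\Delta^\vee$, and
\[
\xi^\perp=T,\qquad \xi^2=-\det M/\Delta,\qquad \xi.r=2.
\]
It follows that $\xi+r$ has the same square and the same class as $\xi$. It is primitive too, because its restriction to $T$ is $\zeta$. By Eichler's criterion, $\xi^\perp$ and $(\xi+r)^\perp$ are $\Gamma_{T_\Delta}$-equivalent. They are two branches of one divisor in $\FF_{T_\Delta}$, and they cross along $\zeta^\perp\subset\DD_T$.

Let $F$ be a form of type $(w,k)$ for $T_\Delta$, of order $a$ along $\xi^\perp$. It then has order $a$ along $(\xi+r)^\perp$ as well. Lemma \ref{restrict} gives a form of type $(w+a,k)$ for $T$, which vanishes to order at least $a$ along $\zeta^\perp$. By Theorem \ref{pencil}, $w+a\geq20k+a$. This proves:

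\begin{Prop}\label{four}
For $\Delta=133,141,149,157$ we have $s(T_\Delta)\geq20$.
\end{Prop}

\subsection{The discriminants $d\leq96$}
For each $d$ in Table \ref{classes} we list classes $\gamma\in D(L_d)$ with $q(\gamma)\equiv-\Delta/d\pmod2$, in the notation of \eqref{disc}. For fixed $d$ they are distinct up to sign, and none has order two.

\begin{table}[ht]
\caption{Heegner divisors for $L_d$}
\label{classes}
\begin{tabular}{|c|c|c||c|c|c||c|c|c|}
\hline
$d$&$\Delta$&$\gamma$&$d$&$\Delta$&$\gamma$&$d$&$\Delta$&$\gamma$\\\hline
48&141&$(7,0)$&66&149&$(3,1)$&84&149&$(5,\pm1)$\\\hline
50&157&$9$&68&141&$15$&92&157&$3,\ 43$\\\hline
54&141&$(5,0)$&72&141&$(1,0)$&96&157&$(15,\pm1)$\\\hline
56&149&$5$&74&149&$7$&96&141&$(9,0)$\\\hline
60&157&$(1,1)$&78&157&$(11,1)$&96&133&$(13,\pm1)$\\\hline
62&157&$19$&80&157&$1$&&&\\\hline
\end{tabular}
\end{table}

Let $\xi\in L_d^\vee$ have class $\gamma$ and square $-\Delta/d$. We claim that $\xi^\perp\cong T_\Delta$. As $\Delta$ is squarefree, $\xi$ is primitive and $D(\xi^\perp)$ is cyclic of order $\Delta$. A discriminant form on this group is determined by the Legendre symbols $(u/p)$ for $p\mid\Delta$, where $u/\Delta$ is any value of the form with $p\nmid u$. By Milgram's formula, the product of these symbols is fixed by the signature. This proves the claim for the primes 149 and 157.

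For $\Delta=133$ and $141$ it remains to compare the symbols at $p=19$ and $p=47$ respectively. If $x\in L_d$ has $x.\xi=1$, its projection to $\xi^\perp$ has square $d/\Delta$ modulo 2. So we may take $u=d$ for $\xi^\perp$, and $u=-\det M$ for $T_\Delta$. Modulo 19 we have $96\equiv1$ and $-242\equiv9^2$. Modulo 47 we have
\[
48\equiv1,\quad54\equiv17^2,\quad68\equiv16^2,\quad72\equiv5^2,\quad96\equiv7^2,\quad-232\equiv12^2.
\]
The claim follows.

Now let $F$ be a form of type $(w,k)$ for $L_d$, and suppose that $s=w/k<20$. By Lemma \ref{restrict} and Proposition \ref{four},
\[
\dv F\geq\frac k2H(0,1)+(20k-w)\sum_\gamma H\Bigl(\gamma,\frac\Delta{2d}\Bigr),
\]
where the sum runs over the listed classes. The divisors on the right have no common components. Proposition \ref{degree} gives
\[
s\geq\frac{211}{\sqrt d}\Bigl(\frac12+(20-s)\Sigma_d\Bigr),\qquad\Sigma_d=\sum_\gamma\Bigl(\frac\Delta{2d}\Bigr)^{19/2}.
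\]
For $d\leq80$ we have $\Sigma_d\geq(141/144)^{19/2}>0.8$. In the remaining cases,
\[
\Sigma_{84}>2(0.31),\qquad\Sigma_{92}>2(0.22),\qquad\Sigma_{96}>2(0.147)+0.053+2(0.030).
\]
Thus $\Sigma_d>0.4$ and $211/\sqrt d>21.5$ throughout. We get $s\geq10.75+8.6(20-s)$, and so $s>19.03$. We record the outcome.

\begin{Prop}\label{upto96}
For $48\leq d\leq84$ and $d=92,96$ we have $s(L_d)>19$.
\end{Prop}

\subsection{The discriminant $d=108$}
Here we use case V and pass through two hyperplanes in turn. Consider
\[
r=R'+C_3+2e,\qquad\delta=R+e-f.
\]
Then $r^2=-4$, $\delta^2=-2$ and $(r.C_i)=(8,4,-2)$. Write $\pi(r)=2\sigma_1$ and $\pi(\delta)=\sigma_2$. The vectors $\sigma_1,\sigma_2$ span a saturated sublattice of $\widetilde M^\vee$, since their components $e$ and $e-f$ form a basis of $U$. Their orthogonal complement $B\subset\widetilde M$ has the basis
\[
b_1=C_1-2e-4f,\qquad b_2=C_2+2e-2f,\qquad b_3=C_3+2e+f.
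\]
In the basis $b_3,\ b_1+2b_3,\ b_2-4b_1-11b_3$ its Gram matrix is that of $A_2\oplus\langle-36\rangle=B_{108}(-1)$. Therefore
\[
L=B^\perp=\pi^{-1}(\Z\sigma_1+\Z\sigma_2)
\]
has the signature and discriminant form of $L_{108}$, and is isomorphic to it.

Let $\xi_1\in L^\vee$ be the functional giving the coefficient of $\sigma_1$. Then $\xi_1.r=2$, and $\xi_1+r$ restricts to the primitive vector $\zeta'$ on $T$. As before, $\xi_1$ and $\xi_1+r$ are $\Gamma_L$-equivalent. Put $L'=\xi_1^\perp=T+\Z\delta$, and let $\xi_2\in L'^\vee$ give the coefficient of $\delta$. Its kernel is $T$, and the reflection $s_\delta\in\Gamma_{L'}$ sends it to $\xi_2+\delta$.

Let $F$ be a form of type $(w,k)$ for $L$, of order $a_1$ along $\xi_1^\perp$. Lemma \ref{restrict} gives a form $F'$ for $L'$, which vanishes to order at least $a_1$ along the hyperplane cut out by $\xi_1+r$. Let $a_2$ be its order along $\xi_2^\perp$. It also has order $a_2$ along $(\xi_2+\delta)^\perp$, and order at least $k$ along $\delta^\perp$. The last two hyperplanes are distinct, and both cut out $\zeta^\perp$ on $\DD_T$. Restricting once more, we obtain a form of type $(w+a_1+a_2,k)$ for $T$ with $m\geq k+a_2$ and $m'\geq a_1$. Theorem \ref{pencil} now reads
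\[
w+a_1+a_2\geq19k+(k+a_2)+a_1.
\]
This proves:

\begin{Prop}\label{108}
We have $s(L_{108})\geq20$.
\end{Prop}

By Propositions \ref{upto96}, \ref{108} and \ref{dictionary}(a), $\FF_{L_d}$ is uniruled in all sixteen cases. It is a finite cover of a variety birational to $\CC_d$, so we conclude:

\begin{Cor}\label{uniruled}
For $48\leq d\leq84$ and $d=92,96,108$, the moduli space $\CC_d$ is uniruled.
\end{Cor}

\section{Uniruledness of $\NN_d$ for $d=62,74,78$}

Suppose that $d$ is not divisible by 4, by 9, or by an odd prime $p\equiv2\pmod3$. By \cite[Section 5]{Has00}, $L_d$ is then the primitive cohomology lattice of a polarized K3 surface of degree $d$. The Torelli theorem identifies $\NN_d$ with an open subset of $\FF_{L_d}$. The condition holds for $d=62,74,78$, and we have just shown that $\FF_{L_d}$ is uniruled for these values. This proves Theorem \ref{K3}.

\section{The Kodaira dimension of $\CC_d$ for $d=90,120,132,180$}\label{nonneg}

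For the four remaining discriminants $d=6\nu$ we follow the strategy of \cite{GHS07,TVA}, which rests on Borcherds' form $\Phi_{12}$.

\begin{Thm}[{\cite[Theorem 8.2 and Corollary 8.12]{GHS13}}]\label{Borcherds}
Let $L_d\subset U^{\oplus2}\oplus E_8(-1)^{\oplus3}$ be a primitive embedding whose orthogonal complement has $2N>0$ roots. The quasi-pullback of $\Phi_{12}$ is a nonzero cusp form $\Phi$ for $\Gamma_{L_d}$, of weight $12+N$ and character $\det$. It vanishes on each hyperplane of $\DD_{L_d}$ cut out by a root of the ambient lattice.
\end{Thm}

In \cite{TVA} the embeddings are chosen so that $\Phi$ is modular for the larger group $\Gamma_d$. We avoid this constraint by multiplying $\Phi$ by its conjugate.

It suffices to embed $B_d=A_2(-1)\oplus\langle2\nu\rangle$ in $U\oplus E_8(-1)$. The latter has a basis of simple roots $\alpha_0,\dots,\alpha_9$, where $\alpha_1,\dots,\alpha_9$ form a chain and $\alpha_0$ is joined to $\alpha_3$. Let $\omega_0,\dots,\omega_9$ be the dual basis. Then $\omega_i.\omega_j$ is the determinant of the Cartan matrix of the diagram left after deleting the path from $\alpha_i$ to $\alpha_j$. Using this, one checks that the vectors $v$ in Table \ref{embeddings} have square $2\nu$.

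We embed $B_d$ as the span of $\alpha_3,\alpha_4,v$. This sublattice is primitive, because $v$ is primitive and the roots $\alpha_2,\alpha_3,\alpha_4\in v^\perp$ project onto generators of $A_2(-1)^\vee$. Since $v$ lies in the fundamental chamber, the root system of $v^\perp$ is generated by the $\alpha_i$ orthogonal to $v$. This yields the other columns of the table.

\begin{table}[ht]
\caption{Embeddings of $B_d$}
\label{embeddings}
\begin{tabular}{|c||c|c|c|c|}
\hline
$d$&$v$&roots of $v^\perp$&roots of $B_d^\perp$&weight of $\Phi$\\\hline
90&$\omega_1+\omega_7+\omega_9$&$D_6+A_1$&$A_3+A_1$&19\\\hline
120&$\omega_1+\omega_7+\omega_8$&$D_6+A_1$&$A_3+A_1$&19\\\hline
132&$\omega_0+\omega_7+\omega_9$&$A_6+A_1$&$A_3+A_1$&19\\\hline
180&$\omega_5+2\omega_8$&$D_5+A_2+A_1$&$A_2+3A_1$&18\\\hline
\end{tabular}
\end{table}

We claim that $\Phi$ vanishes on every component $\rho^\perp$ of the ramification divisor of $\Gamma_d$. The reflection $s_\rho$ acts on $\Z/2\nu\oplus\Z/3$ as $(\pm1,\pm1)$, so in \eqref{refl} we have $m\in\{1,3,\nu,3\nu\}$.
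\begin{itemize}
\item If $m=1$, then $\rho$ is a root and Theorem \ref{Borcherds} applies.
\item If $m=3$, then $\eta$ has square $-2/3$ and class $(0,\pm1)$. The same is true of the projection $\eta_0$ of $\alpha_2$ to $L_d^\vee$. So for one choice of sign, $\alpha_2-\eta_0\pm\eta$ is a root of the ambient lattice which cuts out $\rho^\perp$.
\item If $m\geq\nu$, then $|D(\rho^\perp)|\leq2d/m\leq12$. The restriction of $\Phi^2$ to $\rho^\perp$ has weight at most 38. If it were nonzero, its divisor would contain $H(0,1)$, and Proposition \ref{degree} would give $38\geq263/\sqrt{12}$, which is false.
\end{itemize}

Choose $g\in\Gamma_d\setminus\Gamma_{L_d}$ and set $F=\Phi\cdot g^*\Phi$. This form is $\Gamma_d$-invariant, because $g^2\in\Gamma_{L_d}$ has determinant 1. It satisfies $\dv F\geq2\Ram$, and as a product of two cusp forms it has type $(38,2)$, or $(36,2)$ if $d=180$. In each case $\nu$ has an odd prime factor, so a unipotent element of $\pm\Gamma_d$ acts trivially on $D(L_d)$. By Proposition \ref{dictionary}(b), $K_{\overline\FF}$ is $\Q$-effective for $d=90,120,132$, and $K_{\overline\FF}-\lambda$ is $\Q$-effective for $d=180$. As $\overline\FF$ has canonical singularities and $\lambda$ is big, we obtain:

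\begin{Thm}\label{kappa}
The spaces $\CC_{90}$, $\CC_{120}$ and $\CC_{132}$ have nonnegative Kodaira dimension, and $\CC_{180}$ is of general type.
\end{Thm}

Corollary \ref{uniruled} and Theorem \ref{kappa} cover the twenty discriminants listed in the introduction. The proof of Theorem \ref{main} is complete.

\section{Final Comments and Open Questions}

\subsection{Unirationality}
Our proof shows that the canonical class is not pseudoeffective. It does not exhibit a rational curve through the generic point of $\CC_d$, nor a description of the generic cubic of the kind given in \cite{Nue17}. Theorem \ref{main} does reduce the classification of the unirational $\CC_d$ to sixteen cases.

\begin{Ques}
Is every uniruled $\CC_d$ unirational, or at least rationally connected?
\end{Ques}

\subsection{A note about the slopes}
The bound in Proposition \ref{108} is attained. For $d=108$ and $v=\omega_2+\omega_8$, the construction of Section \ref{nonneg} gives the root system $A_3+2A_1$ and a cusp form of weight 20. Hence $s(L_{108})=20$.

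\begin{Ques}
For which $d$ is $s(L_d)$ equal to the smallest weight of a cuspidal quasi-pullback of $\Phi_{12}$?
\end{Ques}

\end{document}
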